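\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ass}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{Highly-oscillatory problems with periodically vanishing frequencies: the threshold of diffusion in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The actions of a system of fast coupled oscillators make a small jump each time the frequencies vanish. We study how these jumps accumulate in a deterministic, time-periodic Hamiltonian system with any number of degrees of freedom. For typical modulations with sufficiently many zeros per period, we prove that the transition predicted by Chirikov's criterion takes place at the predicted exponent. Below it, most solutions keep their actions for all time. Above it, and as long as the jumps remain small, the vector of actions converges in law to an explicit non-degenerate diffusion. As an application, we derive the discrete heat equation and the approach to equilibrium for a periodically driven nonlinear Schr\"odinger chain.
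\end{abstract}

\section{Introduction}
\subsection{Context}
This article deals with the long-time behaviour of the equation
\begin{equation}\label{eq-U}
\dot U(t)=\frac{\gamma(t)}{\eps}AU(t)+\lambda f(U(t))\in\R^{2d},\qquad \lambda=\eps^{-b},\quad b\ge0.
\end{equation}
The matrix $A$ generates rotations with frequencies $\omega_1,\dots,\omega_d$ in $d$ symplectic planes, the field $f$ is Hamiltonian, and {\sl $\gamma$ is a periodic function with zeros of multiplicity $p$}. A change of time scale removes the factor $\lambda$ in front of $f$, and $\lambda$ then measures the time between two zeros.

Chartier, Lemou, M\'ehats and Vilmart \cite{CLMV19} studied a single zero, for $\lambda=1$, $e^{2\pi A}=\mathrm{Id}$ and general $f$. They proved that averaging remains valid on bounded intervals with an error of order $\eps^{1/(p+1)}$, computed the jump responsible for this error, and built a uniformly accurate scheme on it (see also \cite{NS12} for the Hamiltonian case). When the zeros recur, the jumps add up, and one needs to know which model replaces the averaged equation.

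The expected answer goes back to Chirikov \cite{Chi79}; see also \cite{NV06}. Put
\begin{equation}\label{deltaK}
\delta=\lambda\,\eps^{\frac1{p+1}},\qquad K=\lambda\delta .
\end{equation}
A zero of $\gamma$ changes the actions by $O(\delta)$, and this shifts the phases at the next zero by $O(K)$. If $K\gg1$, the phases should behave as independent variables, and the actions should diffuse on the time scale $\delta^{-2}$. The difficulty is that the motion is not uniformly hyperbolic, as is well known for the standard map with large parameter $K$.

For that map, Blumenthal, De Simoi and Zhang \cite{BDZ20} proved a central limit theorem for $o(K^{1/4})$ iterates. Positive Lyapunov exponents were obtained with added noise in \cite{BXY17}, and without noise in the preprints \cite{Ope26,Sli26}. Dolgopyat \cite{Dol12} derived a Markov process with drift and jumps for one fast phase in the presence of capture into resonance. Closest in spirit to our setting, Dolgopyat, Fayad and Okunev \cite{DFO26} study periodic iterations of random maps of surfaces. With more degrees of freedom, diffusive behaviour has been studied for special initial measures attached to normally hyperbolic laminations \cite{KZZ15}, and a diffusion limit is known for weakly coupled systems which are already uniformly hyperbolic \cite{DL11}.

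We prove a diffusion limit for integrable oscillators with a Hamiltonian coupling, in any dimension and for absolutely continuous initial data. The number $\delta^{-2}$ of passages may be {\sl any} power of $K$.

\subsection{Formulation in action-angle variables and main results}
Let $\T=\R/2\pi\Z$. In symplectic polar coordinates, \eqref{eq-U} becomes
\begin{equation}\label{eq-I}
\dot\theta=\frac{\gamma(t)}{\eps}\,\omega+\lambda\,\partial_IV(\theta,I),\qquad \dot I=-\lambda\,\partial_\theta V(\theta,I),
\end{equation}
with $\theta\in\T^d$ and $I$ in an open set $\mathcal O\subset\R^d$. We write $V=\sum_kV_k(I)e^{ik\cdot\theta}$, denote the mean over $\T^d$ by $\langle\cdot\rangle$, and put $h=\langle V\rangle$.

\begin{ass}\label{hyp1}
The vector $\omega$ is Diophantine and $V$ is real-analytic. For every $I\in\mathcal O$, the Hessian $h''(I)$ is invertible and the set $\{k:V_k(I)\ne0\}$ spans $\R^d$.
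\end{ass}

\begin{ass}\label{hyp2}
The function $\gamma_0$ is smooth and $1$-periodic, with $q\ge1$ zeros per period. They are denoted by $t_j$, with $0<t_0<\dots<t_{q-1}<1$ and $t_{j+q}=t_j+1$. For some integer $p\ge1$,
$$\gamma_0(t)\sim(p+1)\beta_j(t-t_j)^p\quad\mbox{as }t\to t_j,\qquad\beta_j\ne0.$$
\end{ass}

We embed $\gamma_0$ in a finite-dimensional family. Fix times $\tilde t_j\in(t_{j-1},t_j)$ with $\tilde t_0=0$ and $\tilde t_{j+q}=\tilde t_j+1$. Fix also non-zero smooth functions $0\le\psi_j\le\frac12$, supported in $(t_j,\tilde t_{j+1})$, with $\psi_{j+q}(t)=\psi_j(t-1)$. For $c\in[-1,1]^Q$, extended to a $Q$-periodic sequence, we take
\begin{equation}\label{gammac}
\gamma(t)=\gamma_0(t)\Big(1+\sum_jc_j\psi_j(t)\Big).
\end{equation}
This function is periodic and has the same zeros as $\gamma_0$. If $Q=q$, it also has the same period. The limit model is the diffusion with generator
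\begin{equation}\label{defL}
\cL=\frac12\nabla\cdot\big(D(I)\nabla\big),\qquad D(I)=C_\gamma\sum_{k\ne0}\frac{|V_k(I)|^2}{|k\cdot\omega|^{\frac2{p+1}}}\,kk^T,
\end{equation}
where
$$C_\gamma=\sum_{j=0}^{q-1}\Big|\int_\R e^{i\beta_j\varsigma^{p+1}}d\varsigma\Big|^2>0.$$
The matrix $D$ is positive definite and does not depend on $c$.

\begin{theorem}\label{thm:main}
Suppose that Assumptions \ref{hyp1} and \ref{hyp2} hold. Let $\cU$ be a bounded open set with smooth boundary and $\overline\cU\subset\mathcal O$. Consider \eqref{eq-I}, \eqref{gammac} with an initial datum distributed according to a fixed probability density on $\T^d\times\cU$.
\begin{itemize}
\item[(i)] Let $0\le b<\frac1{2(p+1)}$. For every $Q$ and every $c$, $\sup_{t\ge0}|I(t)-I(0)|$ tends to $0$ in probability as $\eps\to0$.
\item[(ii)] Let $\frac1{2(p+1)}<b<\frac1{p+1}$. There is $Q_0$ with the following property. For every $Q\ge Q_0$ there are sets $\cX_\eps\subset[-1,1]^Q$ of Lebesgue measure $O(\eps^2)$, independent of the initial density, such that the process
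$$t\mapsto I(t/\delta^2),$$
stopped when it leaves $\cU$, converges in law to the diffusion with generator $\cL$, stopped when it leaves $\cU$. The convergence holds in $C([0,T],\R^d)$ for every $T$, as $\eps\to0$, uniformly in $c\notin\cX_\eps$.
\end{itemize}
If $V$ is a trigonometric polynomial in $\theta$, then $Q_0$ does not depend on $\cU$.
\end{theorem}

By the Borel--Cantelli lemma, (ii) holds {\sl for almost every fixed $c$} along the sequence $\eps=1/n$. The equation is then deterministic and periodic, with a period independent of $\eps$, and only the initial datum is random.

The range of $b$ in (ii) is the whole range in which $K\to\infty$ and $\delta\to0$. Part (i) follows from KAM theory, and shows that the lower end of this range is sharp. The theorem has two limitations. The integer $Q_0$ is large, and it grows as $b$ approaches either end of the range. Moreover, (ii) says nothing about a prescribed value of $c$, such as $c=0$.

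As an example, consider the Schr\"odinger chain
\begin{equation}\label{chain}
i\dot u_l=\frac{\gamma(t)}\eps\varpi_lu_l+\lambda\big(|u_l|^2u_l+u_{l-1}+u_{l+1}\big),\qquad0\le l\le d,
\end{equation}
with $u_{-1}=u_{d+1}=0$ and with $(\varpi_l-\varpi_0)_{1\le l\le d}$ Diophantine.

\begin{corollary}\label{coro}
Let $b$ be as in (ii) and let $Q$ be large enough. For almost every $c$, and for every initial law with a density on the unit sphere of $\mathbb C^{d+1}$, the limits $e_l(t)=\lim\E|u_l(t/\delta^2)|^2$ exist as $\eps=1/n\to0$. They solve the discrete heat equation
$$\dot e_l=w_{l+1}(e_{l+1}-e_l)-w_l(e_l-e_{l-1}),$$
where $w_0=w_{d+1}=0$ and $w_l=C_\gamma|\varpi_l-\varpi_{l-1}|^{-2/(p+1)}$ otherwise. If $n\to\infty$ and then $t\to\infty$, the law of $(|u_l(t/\delta^2)|^2)_l$ tends to the uniform law on the simplex.
\end{corollary}

Section \ref{sec-av} reduces \eqref{eq-I} to a sequence of symplectic maps. Section \ref{sec-noise} shows that adding a very small noise does not change the limit law. The only estimates needed there concern fewer than $Q$ consecutive maps, for which the $c_j$ are independent. Conservation of volume then extends them to whole orbits. Section \ref{sec-mm} treats the noisy model by a micro-macro decomposition of its density.

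We borrow several ideas: the anti-integrable form of twist maps \cite{AA90}, the fractional moments of localization theory \cite{AM93}, Hopf's ergodicity argument \cite{Hop39}, and the control of a flux by a Dirichlet form \cite{KV86}.

Throughout, $\eps$ is small enough. The letter $C$ denotes constants which do not depend on $\eps$, on $c$ or on the time index.

\section{Averaging results}\label{sec-av}
\subsection{Preliminaries}
The jump at $t_j$ is generated by the function
\begin{equation}\label{defW}
W_j(x,I)=\int_\R(V-h)(x+\beta_j\varsigma^{p+1}\omega,I)\,d\varsigma=\sum_{k\ne0}V_k(I)e^{ik\cdot x}\int_\R e^{i\beta_j(k\cdot\omega)\varsigma^{p+1}}d\varsigma .
\end{equation}
It is the Hamiltonian form of the jump found in \cite{CLMV19}. The last integral has modulus equal to a positive constant times $|k\cdot\omega|^{-1/(p+1)}$, and its partial integrals are bounded by a multiple of this quantity. Hence $W_j$ is well defined and analytic, and
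\begin{equation}\label{sumD}
D=\sum_{j=0}^{q-1}D_j,\qquad D_j=\langle\partial_xW_j\,\partial_xW_j^T\rangle .
\end{equation}
The next two lemmas show that no Morse condition on $W_j$ is required.

\begin{lemma}\label{lem:trans}
Let $I\in\mathcal O$, and let the columns of $\binom XY$ form a basis of a Lagrangian subspace of $\R^{2d}$. Then $x\mapsto\det(Y-\partial_x^2W_j(x,I)X)$ does not vanish identically.
\end{lemma}
\begin{proof}
Write $W=W_j(\cdot,I)$. The subspace has the form $\{(e,Be+e'):e\in E,\ e'\in E^\perp\}$, where $E\subset\R^d$ is a subspace and $B$ is symmetric on $E$. The determinant vanishes at $x$ exactly when the quadratic form $W''(x)|_E-B$ is degenerate.

Suppose that this happens everywhere, and take $x$ in the open set where the rank of this form is maximal. Near $0\in E$, the gradient of $u(e)=W(x+e)-\frac12Be\cdot e$ has constant rank less than $\dim E$. Its level sets are pieces of affine subspaces \cite{HN59}. Indeed, their tangent space $\ker u''$ is the orthogonal complement of the tangent space to the image of $\nabla u$ at a fixed point.

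Thus, for some $e\ne0$, the function $t\mapsto u(te)$ is affine near $0$, and by analyticity on $\R$. So $W(x+te)$ is a bounded polynomial in $t$, hence a constant. The closure of this line in $\T^d$ is a translated subtorus. Therefore $k\cdot\nabla W(x)=0$ for some $k\in\Z^d\setminus\{0\}$. There are countably many $k$, so one of the analytic functions $k\cdot\nabla W$ vanishes identically. This contradicts the spanning condition in Assumption \ref{hyp1}.
\end{proof}

We put $a_j=\int\gamma_0\psi_j\,dt$, which is not zero.

\begin{lemma}\label{lem:type}
Let $\cK'\subset\mathcal O$ be compact. There are an integer $\nu\ge1$ and a constant $C$ such that, with $s=\frac1{2\nu}$,
$$\int_0^1|F(\xi)|^{-s}d\xi\le C$$
whenever $F$ is within distance $1/C$, in $C^{\nu+1}([0,1])$, of a function
\begin{equation}\label{family}
\xi\mapsto\det\big(Y-\partial_x^2W_j(x+a_j\xi\omega,I)X\big)
\end{equation}
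with $x\in\T^d$, $I\in\cK'$ and $\binom XY$ an orthonormal Lagrangian frame. If $V$ is a trigonometric polynomial in $\theta$, then $\nu$ does not depend on $\cK'$.
\end{lemma}
\begin{proof}
Lines of direction $\omega$ are dense in $\T^d$. By Lemma \ref{lem:trans}, the functions \eqref{family} form a compact family of non-zero analytic functions. So there is $\nu$ such that $\max_{0\le l\le\nu}|F^{(l)}(\xi)|$ is bounded below on $[0,1]$, for these functions and for those close to them.

Cut $[0,1]$ into a bounded number of intervals, on each of which one of these derivatives is bounded below. The elementary sublevel estimate on each interval gives $|\{|F|\le t\}|\le Ct^{1/\nu}$, and the bound follows.

If $V$ is a trigonometric polynomial, \eqref{family} is a non-zero sum of a bounded number of exponentials. Its order of vanishing at any point is less than that number.
\end{proof}

\subsection{The discrete model}
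Put $h_j=(t_{j+1}-t_j)h$ and $\Gamma_j=\int_{t_j}^{t_{j+1}}\gamma_0\,dt$.

\begin{proposition}\label{prop:red}
Let $0\le b<\frac1{p+1}$, let $\cK'\subset\mathcal O$ be compact and let $n_0\ge1$. There are smooth functions $W_j^\eps(x,I,c_j)$ and $h_j^\eps(I,c_j)$, $q$-periodic in $j$, which converge to $W_j$ and $h_j$ in $C^{n_0}(\T^d\times\cK'\times[-1,1])$. There are also symplectic coordinates $z_j=(x_j,I_j)$ at time $\tilde t_j$ in which, for actions in $\cK'$, the flow from $\tilde t_j$ to $\tilde t_{j+1}$ is the map $F_j:(x,I)\mapsto(x',J)$ defined by
\begin{equation}\label{map}
\begin{aligned}
I&=J+\delta\,\partial_xW_j^\eps(x,J),\\
x'&=x+\frac{\Gamma_j+a_jc_j}{\eps}\,\omega+\lambda\nabla h_j^\eps(J)+\delta\,\partial_IW_j^\eps(x,J).
\end{aligned}
\end{equation}
Moreover, $|I(t)-I_j|\le C\delta$ on $[\tilde t_j,\tilde t_{j+1}]$. A smooth initial density supported in the interior of $\T^d\times\cK'$ gives $z_0$ a density $\rho_0$ such that
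\begin{equation}\label{rho0}
\|\rho_0\|_\infty+\lambda^{-1}\|\partial_I\rho_0\|_\infty\le C.
\end{equation}
\end{proposition}
\begin{proof}
Let $r=\eps^{1/(p+1)}$ and $\varrho(t)=r+\min_j|t-t_j|$. We say that a family of functions belongs to $\mathcal S^k$ if its derivatives of order $a$ in $t$, and of any order in $(\theta,I,c)$, are $O(\varrho^{-a}(r/\varrho)^k)$ for $I$ near $\cK'$. Let $\zeta(t)=\sum_j\zeta_0((t-t_j)/r)$, where $\zeta_0\in C_c^\infty(\R)$ equals $1$ near $0$. Then $\eps(1-\zeta)/\gamma\in r\mathcal S^p$, and $\zeta$ belongs to every $\mathcal S^k$.

Suppose that the Hamiltonian has the form
\begin{equation}\label{nf}
\eps^{-1}\gamma(t)\,\omega\cdot I+\lambda\big(\bar H(t,I)+R(t,\theta,I)\big),
\end{equation}
with $\bar H-h\in\delta\mathcal S^0$, $R\in\mathcal S^k$ and $\langle R\rangle=0$. Initially this holds with $k=0$. As $\omega$ is Diophantine, we may define
$$\chi=\lambda\eps\,\frac{1-\zeta}{\gamma}\,(\omega\cdot\partial_\theta)^{-1}R\in\delta\mathcal S^{k+p}.$$
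Let $\phi_u$ be the Hamiltonian flow of $\chi$ at frozen $t$. The change of variables $\phi_1$ replaces $\bar H+R$ by
$$(\bar H+R)\circ\phi_1-\int_0^1\big((1-\zeta)R+\lambda^{-1}\partial_t\chi\big)\circ\phi_u\,du=\bar H+\zeta R-\lambda^{-1}\partial_t\chi+P,$$
where $P\in\delta\mathcal S^{k+p}$ and $\lambda^{-1}\partial_t\chi\in\mathcal S^{k+p+1}$. After adding $\langle P\rangle$ to $\bar H$, we recover \eqref{nf} with $k+p$ in place of $k$. We repeat this step until $k\ge(n_0+3)(p+1)+2$. All these changes of variables are local in $t$ and $O(\delta)$-close to the identity.

On $[\tilde t_j,\tilde t_{j+1}]$ we now use the filtered angle
$$x=\theta-\Phi_j(t,I),\qquad\Phi_j=\int_{t_j}^t\big(\eps^{-1}\gamma\,\omega+\lambda\,\partial_I\bar H\big)dt',$$
and we let $z_j$ be the value of $(x,I)$ at $\tilde t_j$. The Hamiltonian becomes $\lambda R(t,x+\Phi_j,I)$. Put $t=t_j+r\varsigma$. The derivatives of $\Phi_j$ in $(I,c_j)$ are $O(1+|\varsigma|^{p+1})$, because those involving $c_j$ vanish unless $|\varsigma|\ge1/(Cr)$. So the $C^{n_0+3}$ norm of the Hamiltonian is at most $C\lambda(1+|\varsigma|)^{-2}$, and the time integral of this norm is $O(\delta)$.

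By the Hamilton--Jacobi equation, the flow has a generating function $x\cdot J+\delta W_j^\eps(x,J)$, with
$$W_j^\eps=\int R(t_j+r\varsigma,x+\Phi_j,J)\,d\varsigma+O(\delta)\quad\mbox{in }C^{n_0}.$$
For fixed $\varsigma$, $\Phi_j$ tends to $\beta_j\varsigma^{p+1}\omega$. At each step of the construction, $R$ and $\chi/\delta$ have limits $R^0$ and $\chi^0$, together with their derivatives. One step replaces $R^0$ by
$$R^0-\big(\partial_\varsigma+(p+1)\beta_j\varsigma^p\,\omega\cdot\partial_\theta\big)\chi^0,\qquad\chi^0=O(|\varsigma|^{-p}).$$
This leaves $\int R^0(\varsigma,x+\beta_j\varsigma^{p+1}\omega,J)\,d\varsigma$ unchanged, and the initial value of this integral is $W_j$. Dominated convergence gives $W_j^\eps\to W_j$.

Finally, passing from $\Phi_j$ to $\Phi_{j+1}$ adds $\Phi_j(t_{j+1},J)$ to the angle. This gives \eqref{map} with $h_j^\eps=\int_{t_j}^{t_{j+1}}\bar H\,dt$. The bound \eqref{rho0} follows from $\partial_I\Phi_0=O(\lambda)$.
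\end{proof}

\subsection{Stability below the threshold}
We use the KAM theorem in the following form \cite{Pos82,Sha00}. Let $F(x,y)=(x+\nabla E(y),y)$, where $E$ is analytic with invertible Hessian near a closed cube $Y$. Suppose that smooth exact symplectic maps converge to $F$ in $C^{n_0}$ near $\T^d\times Y$, with $n_0$ large in terms of $d$. Then they have invariant tori, $o(1)$-close to the tori $y=\mathrm{const}$, which fill $\T^d\times Y$ up to a set of measure $o(1)$.

\begin{proof}[Proof of Theorem \ref{thm:main} (i)]
Here $K\to0$ and $\delta\to0$. Let $I_*\in\overline\cU$, and let $y=\lambda(I-I_*)$ range over a small fixed cube. By \eqref{map}, the map over the time $Q$, which is a period of $\gamma$, is $o(1)$-close in $C^{n_0}$ to
$$(x,y)\mapsto\big(x+x_*+Q\lambda(\nabla h(I_*+y/\lambda)-\nabla h(I_*)),\,y\big)$$
for some $x_*\in\T^d$. Along any sequence $\eps\to0$ on which $(x_*,I_*)$ converges, these maps converge to a non-degenerate analytic integrable map. Hence the proportion of the domain filled by invariant tori tends to $1$, uniformly in $I_*$. We conclude by covering $\overline\cU$ with $O(\lambda^d)$ such cubes and using $|I(t)-I_j|\le C\delta$.
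\end{proof}

\section{Comparison with a noisy model}\label{sec-noise}
From now on, $b$ is as in (ii). Then $\delta$ and $1/K$ are positive powers of $\eps$, and
$$K\le\lambda,\qquad\lambda^{-1}\le\delta,\qquad\lambda^2\eps\to0,\qquad\delta^{-2}\le\eps^{-1}.$$
Fix a smooth open set $\cU'$ and compact sets $\cK$, $\cK'$ with $\cU\Subset\cU'\Subset\cK\Subset\cK'\subset\mathcal O$. We take $\nu$ and $s$ from Lemma \ref{lem:type}, and apply Proposition \ref{prop:red} with $n_0=\nu+4$. By approximation in $L^1$, we may assume that the initial density is smooth and compactly supported in $\T^d\times\cU$.

\subsection{The linearized recursion}
Given $\eta_j\in[-1,1]^d$, we call {\it $\eta$-orbit} a sequence such that
$$z_{j+1}=F_j(z_j)+(0,\eta_{j+1}/\lambda).$$
We denote by $J_j$ the action of $F_j(z_j)$. The action moves by $O(\delta)$ at each step. For fixed $\eta$, a finite piece of orbit is parametrized by any one of its points, and the measure $\mu=dx_j\,dI_j$ does not depend on $j$.

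Put
$$P_j=\partial_I^2h_j^\eps+\frac\delta\lambda\,\partial_I^2W_j^\eps,\qquad E_j=\mathrm{Id}+\delta\,\partial_x(\partial_IW_j^\eps),\qquad B_j=E_j^TP_j^{-1},\qquad\Delta_j=\det\partial_x^2W_j^\eps,$$
all evaluated at $(x_j,J_j)$. Differentiating \eqref{map}, we obtain
\begin{equation}\label{dI}
\lambda\,dI_j=P_{j-1}^{-1}dx_j-B_{j-1}^Tdx_{j-1}=B_jdx_{j+1}+(K\partial_x^2W_j^\eps-B_jE_j)\,dx_j.
\end{equation}
So the components $\xi_j=dx_j$ of a tangent vector satisfy
\begin{equation}\label{jac}
B_{j-1}^T\xi_{j-1}+v_j\xi_j+B_j\xi_{j+1}=0,\qquad v_j=K\partial_x^2W_j^\eps-B_jE_j-P_{j-1}^{-1}.
\end{equation}
The matrices $B_j^{\pm1}$ are bounded, and
\begin{equation}\label{der}
\begin{gathered}
|dB_j|\le C\delta(|dx_j|+|dx_{j+1}|),\qquad|d\Delta_j|\le C|dx_j|+C\lambda^{-1}|dx_{j+1}|,\\
|dv_j|\le CK|dx_j|+C\delta(|dx_{j-1}|+|dx_{j+1}|).
\end{gathered}
\end{equation}
Lift the angles to $\R^d$. Over any ball of actions of small fixed radius, $(x_{k-1},x_k)$ is a system of coordinates, which we call {\it chart $k$}. In this chart, $\mu$ has density $\lambda^{-d}|\det B_{k-1}|$.

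Applying Lemma \ref{lem:type} with $(X,Y)=(\mathrm{Id},0)$ along the lines of direction $\omega$, we also get
\begin{equation}\label{onesite}
\mu\{I_j\in\cK',\ |\Delta_j|\le t\}\le Ct^s\qquad\mbox{for all }t>0.
\end{equation}

\subsection{The exceptional parameters}
In the next lemma the $c_i$ are independent variables. Fix $\eta$, an index $j$ and a point $z_j$ with action within $O(\delta)$ of $\cK$. For $i>j$, with $i-j$ bounded, let $S_i$ be the matrix such that $\xi_i=S_i\xi_{i+1}$ for all solutions of \eqref{jac} with $\xi_j=0$. We set $\|S_i\|=\infty$ if it does not exist. The quantity
$$Z_i=1+K\|S_i\|+|\Delta_i|^{-1}$$
depends only on $c_j,\dots,c_i$.

\begin{lemma}\label{lem:mom}
We have $\int_{-1}^1Z_i^s\,dc_{i-1}\le C$, uniformly in all the other variables.
\end{lemma}
\begin{proof}
It suffices to bound the mean over $c_{i-1}=c^0+\eps\xi$, $0\le\xi\le1$. The error terms below are measured in $C^{\nu+1}$ with respect to $\xi$. The point $z_{i-1}$ does not depend on $\xi$, and neither does the Lagrangian subspace $\{dx_j=0\}$ at this point. By \eqref{map},
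$$z_i(\xi)=(x+a_{i-1}\xi\omega,I)+O(\lambda\eps),\qquad(x,I)=z_i(0).$$

We write tangent vectors in the components $(dx,dI/\delta)$. Then $DF_{i-1}$ and its inverse are $O(K)$, and the $\xi$-derivatives of $DF_{i-1}$ are $O(K\eps)$. Hence
$$DF_{i-1}(\xi)=\big(\mathrm{Id}+O(K^2\eps)\big)DF_{i-1}(0).$$
Since $K^2\eps\to0$, the subspace $\{dx_j=0\}$ at $z_i(\xi)$ has a frame $\binom XY+o(1)$, where $\binom XY$ is orthonormal, Lagrangian and independent of $\xi$. The $dx$-component of the image of this frame under $DF_i$ is
$$X'=Kh_i''(I)\big(Y-\partial_x^2W_i(x+a_{i-1}\xi\omega,I)X+o(1)\big),$$
and $S_i=(X+o(1))X'^{-1}$. By Cramer's rule, $K\|S_i\|\le C/|F(\xi)|$, where $F$ is the determinant of the matrix in parentheses. Lemma \ref{lem:type}, whose proof is unchanged when $a_j$ is replaced by $a_{j-1}$, bounds the mean of $|F|^{-s}$. With $(X,Y)=(\mathrm{Id},0)$, it also bounds the mean of $|\Delta_i|^{-s}$.
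\end{proof}

Let $\E_c$ denote the mean over the $c_i$. If $\mathcal I$ is a bounded set of pairwise non-adjacent indices, we can integrate successively, starting from the largest index. This gives
\begin{equation}\label{prod}
\E_c\prod_{i\in\mathcal I}Z_i^s\le C.
\end{equation}
For an arbitrary bounded set of indices, the same bound holds with the exponent $s/2$, by the Cauchy--Schwarz inequality between even and odd indices.

We now choose the parameters, in the following order:
\begin{itemize}
\item an integer $m\ge2$ with $K^{-ms/4}\le\eps^4$, and the noise level $\sigma=\delta^3K^{-10m}$;
\item an integer $M$ with $K^{-(M-1)/2}\le\sigma/K$;
\item a number $\alpha>0$ with $K^{-s/20}+\delta\le\eps^{2\alpha}$, and $\kappa=\eps^{\alpha/(d+2)}\ge K^{-1/10}$;
\item an integer $L'$ with $\kappa^{sL'}\le\eps^4$, and $L=(2M+2)L'$;
\item $Q_0=2m+L+2M+3$.
\end{itemize}
The numbers $m$, $M$, $\alpha$, $L$ and $Q_0$ depend only on $d$, $p$, $b$ and $\nu$. With Lemma \ref{lem:type}, this accounts for the last assertion of Theorem \ref{thm:main}. We write $\E_\eta$ for the mean over independent $\eta_j$, uniform in $[-\sigma,\sigma]^d$.

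Two sets of orbits have to be discarded. Put $\Lambda(n)=\frac14$ if $n\ge m$, and $\Lambda(n)=K^m$ otherwise. The first set, $\cN_j$, consists of the points $z_j\in\T^d\times\cK$ whose $0$-orbit {\it fails} to have the following property: for all $j<i<l\le j+2m$, every solution of \eqref{jac} satisfies
\begin{equation}\label{hypb}
|\xi_i|\le\Lambda(i-j)|\xi_j|+\Lambda(l-i)|\xi_l|.
\end{equation}
The second set is a set of $\eta$-orbits:
$$\cY_n=\{I_n\in\cK\}\setminus\bigcup_{n\le k\le n+L}G_k,\qquad G_k=\{|\Delta_i|\ge2\kappa\mbox{ for all }|i-k|\le M\}.$$

\begin{proposition}\label{prop:exc}
Let $Q\ge Q_0$. For $c$ outside a set $\cX_\eps\subset[-1,1]^Q$ of measure $O(\eps^2)$, we have
\begin{equation}\label{small}
\mu(\cN_j)+\E_\eta\,\mu(\cY_j)\le\eps^2\qquad\mbox{for all }j.
\end{equation}
\end{proposition}
\begin{proof}
The left-hand side is $qQ$-periodic in $j$. By Markov's inequality, it suffices to show that its mean over $c$ is $O(\eps^4)$. Each set involves fewer than $Q$ consecutive maps, so the corresponding $c_i$ are independent. We parametrize each piece of orbit by its first point and use Fubini's theorem.

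For almost every $c$, all the $S_i$ exist. They satisfy
\begin{equation}\label{ric}
S_j=0,\qquad S_i=-(v_i+B_{i-1}^TS_{i-1})^{-1}B_i.
\end{equation}
For any solution of \eqref{jac}, the vectors $r_i=\xi_i-S_i\xi_{i+1}$ satisfy $r_j=\xi_j$ and $r_i=S_iB_i^{-1}B_{i-1}^Tr_{i-1}$. Moreover,
$$\xi_i=S_i\cdots S_{l-1}\,\xi_l+\sum_{k=i}^{l-1}S_i\cdots S_{k-1}\,r_k.$$
Since $\|S_k\|\le Z_k/K$, it follows that
$$|\xi_i|\le C\Pi\,\big(K^{-(i-j)}|\xi_j|+K^{-(l-i)}|\xi_l|\big),\qquad\Pi=\prod_{j<k<j+2m}Z_k^2.$$
So \eqref{hypb} holds unless $C\Pi>K^m/4$. As $\E_c\Pi^{s/4}\le C$, this event has probability at most $CK^{-ms/4}\le C\eps^4$.

An orbit in $\cY_n$ has an index with $|\Delta_i|<2\kappa$ within distance $M$ of each of the points $n+(2M+2)l$, $0\le l<L'$. These indices are pairwise non-adjacent, and there are boundedly many ways to choose them. By \eqref{prod}, the probability is at most $C\kappa^{sL'}\le C\eps^4$.
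\end{proof}

From now on $c\notin\cX_\eps$ is fixed, and we no longer average over it.

\subsection{Shadowing}
Let $N=\lceil qT\delta^{-2}\rceil$. For an orbit starting at index $0$, put
$$\tau_*=\min\big(N,\ \inf\{n:I_n\notin\cU'\}\big).$$

\begin{proposition}\label{prop:shad}
Let $\Theta$ be a function of the stopped sequence $(I_{n\wedge\tau_*})_{n\le N}$, bounded by $1$ and $1$-Lipschitz for the supremum norm. Let $\Theta^\eta(z_0)$ be its value on the $\eta$-orbit of $z_0$. Then
$$\int(\Theta^\eta-\Theta^0)\rho_0\,d\mu\to0,$$
uniformly in $\Theta$ and in $\eta_j\in[-\sigma,\sigma]^d$.
\end{proposition}
\begin{proof}
Let $\mathcal G$ be the set of $z_0\in\operatorname{supp}\rho_0$ whose $0$-orbit satisfies $z_j\notin\cN_j$ and $\operatorname{dist}(I_j,\partial\cU')>\delta^3$ for all $j\le\tau_*$. By \eqref{small} and the invariance of $\mu$, its complement has probability at most $CN(\eps^2+\delta^3)=o(1)$.

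Let $z_0\in\mathcal G$ and $n=\tau_*$. Near the orbit of $z_0$, the second line of \eqref{map} determines $J_j$ as a function of the lifted angles $(x_j,x_{j+1})$. With $x_0$ and $x_n$ fixed, the nearby $\eta$-orbits are the solutions of
\begin{equation}\label{bvp}
\lambda\big(J_j+\delta\,\partial_xW_j^\eps(x_j,J_j)-J_{j-1}\big)=\eta_j,\qquad0<j<n.
\end{equation}
The differential of the left-hand side is the block tridiagonal matrix $H$ of \eqref{jac}, with $\xi_0=\xi_n=0$. It is $CK$-Lipschitz for the supremum norms.

We first bound $H^{-1}$ at the $0$-orbit. Let $H\xi=g$ and $0<i<n$, and put $j=\max(0,i-m)$, $l=\min(n,i+m)$. On $[j,l]$, the inhomogeneous recursion has a particular solution of size at most $CK^{2m}\|g\|_\infty$. We subtract it and apply \eqref{hypb}. If an endpoint is at distance less than $m$ from $i$, then $\xi$ vanishes there. Hence $|\xi_i|\le\frac12\|\xi\|_\infty+CK^{3m}\|g\|_\infty$, and
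$$\|H^{-1}\|_\infty\le K^{4m}.$$

By the contraction principle, \eqref{bvp} has a unique solution within distance $K^{-5m-1}$ of the $0$-orbit. Its distance to the $0$-orbit is at most $CK^{4m}\sigma=C\delta^3K^{-6m}$. Call its initial point $\Psi(z_0)$. The actions of the two orbits differ by $o(\delta^3/\lambda)$, so the two orbits have the same $\tau_*$.

The map $\Psi$ is injective on $\mathcal G$. Indeed, two points with the same image have the same $n$. Their orbits, suitably lifted, have the same end angles and are within distance $C\delta^3K^{-6m}$ of each other. They coincide by uniqueness for $\eta=0$.

It remains to compute the Jacobian of $\Psi$. Elimination in \eqref{dI} and \eqref{jac} gives
$$\Big|\det\frac{\partial x_n}{\partial I_0}\Big|=\lambda^d\,|\det H|\prod_{0\le j<n}|\det B_j|^{-1}.$$
Since $\Psi$ preserves $x_0$ and $x_n$, its Jacobian is the ratio of the values of this expression on the two orbits. If $\tilde H$ denotes the matrix at the $\eta$-orbit, then $\|H^{-1}\tilde H-\mathrm{Id}\|_\infty\le\delta^3$. So every eigenvalue of $H^{-1}\tilde H$ is within $\delta^3$ of $1$. The $B_j$ also change by $O(\delta^3)$. The Jacobian is therefore $1+O(N\delta^3)=1+o(1)$.

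By \eqref{rho0}, $\rho_0\circ\Psi=\rho_0+o(1)$. A change of variables now gives
$$\int_{\Psi(\mathcal G)}\Theta^\eta\rho_0\,d\mu=\int_{\mathcal G}\Theta^0\rho_0\,d\mu+o(1).$$
The case $\Theta=1$ shows that $\Psi(\mathcal G)$ has probability $1-o(1)$, and the result follows.
\end{proof}

\section{A micro-macro analysis of the noisy model}\label{sec-mm}
\subsection{The decomposition}
In this subsection and the next, $\eta$ and $n$ are fixed. We consider functions $0\le\rho_k\le C$ on phase space, with $\partial_I\rho_k\in L^2$, which vanish unless $I$ is within $O(\delta)$ of $\cU'$. We regard $R_k=\rho_k(z_k)$ as a function of the $\eta$-orbit, and we put
\begin{equation}\label{defD}
\cD=\cD_n=\sum_{|k-n|\le L+M}\Big(\|R_{k+1}-R_k\|^2+\frac{\sigma^2}{\lambda^2}\|\partial_I\rho_k\|^2\Big).
\end{equation}
Norms are those of $L^2(\mu)$ on $\{I_n\in\cK\}$. Our aim is the estimate \eqref{flux} below. It is stable under mollification, so we may assume that the $\rho_k$ are smooth.

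The quantity $\cD$ controls the variations of $\rho_k$ only at the tiny scale $\sigma/\lambda$. The following vector fields, tangent to approximate unstable and stable spaces, carry this control to large scales.

\begin{lemma}\label{lem:fields}
Let $n\le k\le n+L$ and $K^{-1/10}\le\kappa'\le1$. There are vector fields $X_u^\pm$, $u\in\R^d$, which in chart $k$ have the form
$$X_u^-=(S^-u,u),\qquad X_u^+=(u,S^+u),\qquad|S^\pm|\le\frac C{K\kappa'},\qquad|dS^\pm|\le\frac C{K\kappa'^2}.$$
Let $\Sigma^-$ be the set where $|\Delta_i|\ge\kappa'$ for $k-M<i<k$. Let $\Sigma^+$ be the set where this holds for $k\le i<k+M$. On $\Sigma^\pm$, and for the corresponding indices $i$,
\begin{equation}\label{along}
|X_u^\pm\Delta_i|\le\frac{C|u|}{K\kappa'},\qquad\|X_u^\pm R_{k\pm M}\|_{L^2(\Sigma^\pm)}\le\frac{C|u|}K\sqrt{\cD}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\chi_0:\R\to[0,1]$ be smooth, equal to $0$ on $[-\frac12,\frac12]$ and to $1$ outside $(-1,1)$. We truncate \eqref{ric} by setting
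$$\tilde S_{k-M}=0,\qquad\tilde S_i=-\chi_0(\Delta_i/\kappa')\,(v_i+B_{i-1}^T\tilde S_{i-1})^{-1}B_i,\qquad S^-=\tilde S_{k-1}.$$
By induction, the inverse exists on the support of the cutoff, and $|\tilde S_i|\le C/(K\kappa')$. In chart $k$, \eqref{jac} gives $|dx_i|\le CK^{k-1-i}$ for $i<k$. Then \eqref{der} yields
$$|d\tilde S_i|\le C(K\kappa')^{-2}\big(K^{k-i}+|d\tilde S_{i-1}|\big).$$
Since $(K\kappa')^2\ge K$, induction gives $|d\tilde S_i|\le CK^{k-i}(K\kappa')^{-2}$. For $i=k-1$, this is the bound on $dS^-$.

On $\Sigma^-$ all the cutoffs equal $1$. So the components of $X_u^-$ satisfy $\xi_i=\tilde S_i\xi_{i+1}$ and $\xi_{k-M}=0$. The first bound in \eqref{along} follows from \eqref{der}. By \eqref{dI} and the choice of $M$,
$$|X_u^-R_{k-M}|\le C\lambda^{-1}|\xi_{k-M+1}|\,|\partial_I\rho_{k-M}|\le\frac{C|u|}K\,\frac\sigma\lambda\,|\partial_I\rho_{k-M}|,$$
which gives the second. The field $X^+_u$ is obtained in the same way, by running \eqref{jac} backwards from the index $k+M$.
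\end{proof}

\begin{lemma}\label{lem:dens}
In any unit cube of chart $k$, the complement of $G_{k-1}\cap G_k$ has Lebesgue measure $o(1)$, uniformly.
\end{lemma}
\begin{proof}
Call {\it graph at index $j$} a set $\{x_{j-1}=\phi(x_j)\}$ in chart $j$, where $\phi$ is $1$-Lipschitz on a unit cube. We measure its subsets by $dx_j$. Let $\pi_l$ be the supremum, over all graphs, of the measure of the set where $|\Delta_i|<2\kappa$ for some $j\le i<j+l$. Thus $\pi_0=0$.

On a graph, the action equals a constant $I_*$ up to $O(1/\lambda)$. By \eqref{jac},
$$dx_{j+1}=-K\big(h_j''(I_*)\,\partial_x^2W_j(x_j,I_*)+o(1)\big)dx_j.$$
Fix $\kappa_0>0$. The set where $|\det\partial_x^2W_j(\cdot,I_*)|<\kappa_0$ has measure at most $C\kappa_0^s$. The rest is covered by $C(\kappa_0)$ small cubes on which $|\Delta_j|\ge2\kappa$ and $x_j\mapsto x_{j+1}/K$ is bi-Lipschitz with constant $C(\kappa_0)$. The image of each of them is contained in $C(\kappa_0)K^d$ graphs at index $j+1$, where we extend Lipschitz maps to whole cubes by Kirszbraun's theorem. Therefore
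$$\pi_{l+1}\le C\kappa_0^s+C(\kappa_0)\pi_l.$$
Letting $\eps\to0$ and then $\kappa_0\to0$, we find by induction that $\pi_l\to0$ for every $l$.

Applied to the graphs $x_{k-1}=\mathrm{const}$, this settles the indices $i\ge k$. The same argument, run backwards from $x_k=\mathrm{const}$, settles the indices $i<k$.
\end{proof}

We can now split $R_n$ into a function of the actions and a remainder controlled by $\cD$.

\begin{proposition}\label{prop:mm}
There is a smooth function $\bar\rho(I)$, bounded by $C$ and supported within $O(\delta)$ of $\cU'$, such that
$$\|\nabla\bar\rho\|\le\frac{C\sqrt{\cD}}{\delta\kappa^2},\qquad\big\|\big(R_n-\bar\rho(I_n)\big)\mathbf 1_{\cY_n^c}\big\|\le C\eps^{-\alpha}\sqrt{\cD}.$$
\end{proposition}
\begin{proof}
{\bf Step 1: a Poincar\'e inequality on $G_k$.} Let $n\le k\le n+L$. Apply Lemma \ref{lem:fields} with $\kappa'=\kappa$, and put $\ell=\vartheta K\kappa^2$, where $\vartheta$ is a small constant. Let $\phi_u^\pm$ be the time-one flows of $X_u^\pm$, for $|u|\le2\ell$. By Lemma \ref{lem:fields} and Gronwall's lemma, they have the following properties.
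\begin{itemize}
\item[(a)] At all times in $[-1,1]$, the flows change $\mu$ by a bounded factor.
\item[(b)] A trajectory of $X_u^\pm$ which starts in $G_k$ stays in $\Sigma^\pm$ for these times.
\item[(c)] In chart $k$, the differential of $(u',u)\mapsto\phi_{u'}^+\phi_u^-(z)$ is within $C\vartheta+o(1)$ of the identity. So the image of this map contains the ball of radius $\ell$ around $z$.
\end{itemize}
Fix $u$ and $u'$, and write $z''=\phi_u^-(z)$, $z'=\phi_{u'}^+(z'')$. Then
\begin{align*}
R_k(z)-R_k(z')={}&(R_k-R_{k-M})(z)+(R_{k-M}-R_{k+M})(z'')+(R_{k+M}-R_k)(z')\\
&+\big(R_{k-M}(z)-R_{k-M}(z'')\big)+\big(R_{k+M}(z'')-R_{k+M}(z')\big).
\end{align*}
On the set of $z\in G_k$ such that $z'\in G_k$, each of the five terms has norm at most $C\sqrt{\cD}$. For the first three, this follows from (a) and \eqref{defD}. For the last two, we integrate along the flow and use (a), (b) and \eqref{along}.

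We square, integrate over $(u,u')$ and use (c). This gives
$$\int_{G_k}\int_{z'\in G_k,\,|z'-z|\le\ell}|R_k(z)-R_k(z')|^2\,dz'\,d\mu(z)\le C\ell^{2d}\cD,$$
where $dz'$ is the Lebesgue measure of the lifted chart. Put $\delta'=\vartheta\ell/\lambda=\vartheta^2\delta\kappa^2$. By \eqref{map}, an orbit with $|I_k(z')-I_k(z)|\le\delta'$ has at least $\ell^d/C$ lifts in the ball of radius $\ell$ around $z$. The density of $\mu$ is of order $\lambda^{-d}$. We conclude that
\begin{equation}\label{poinc}
\iint_{G_k\times G_k,\ |I_k(z)-I_k(z')|\le\delta'}|R_k(z)-R_k(z')|^2\,d\mu\,d\mu\le C\delta'^d\,\cD.
\end{equation}

{\bf Step 2: the macroscopic part.} Divide the action space into cubic cells of diameter $\delta'/2$. The orbits with $I_k$ in a given cell are covered by $C(\lambda\delta')^d$ unit cubes of chart $k$. By Lemma \ref{lem:dens}, at least half of them, for the measure $\mu$, belong to $G_{k-1}\cap G_k$.

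Let $\bar\rho_a$ be the mean of $R_n$ over the part of $G_n$ where $I_n$ lies in the cell $a$. By \eqref{poinc},
\begin{equation}\label{cells}
\sum_a\int_{G_n\cap\{I_n\in a\}}|R_n-\bar\rho_a|^2d\mu+\delta'^d\sum_{a,a'\ \mathrm{adjacent}}|\bar\rho_a-\bar\rho_{a'}|^2\le C\cD.
\end{equation}
We define $\bar\rho$ by interpolating the $\bar\rho_a$ with a smooth partition of unity at scale $\delta'$. Then $\delta'\|\nabla\bar\rho\|\le C\sqrt{\cD}$, which is the first estimate. With $f_k=R_k-\bar\rho(I_k)$, we also have $\|f_n\|_{L^2(G_n)}\le C\sqrt{\cD}$.

{\bf Step 3: propagation in time.} The actions $I_k$ and $I_{k+1}$ are joined by a chain of $O(\kappa^{-2})$ cells. This chain lies in a ball around $I_k$ which contains $O(\kappa^{-2d})$ cells. So \eqref{cells} gives $\|\bar\rho(I_{k+1})-\bar\rho(I_k)\|\le C\kappa^{-d-2}\sqrt{\cD}$. As $\kappa^{-d-2}=\eps^{-\alpha}$, we obtain
\begin{equation}\label{shift}
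\|f_{k+1}-f_k\|\le C\eps^{-\alpha}\sqrt{\cD}.
\end{equation}
By the bound on $\nabla\bar\rho$, \eqref{poinc} also holds with $f_k$ in place of $R_k$. In it, we restrict $z'$ to the part of $G_{k-1}\cap G_k$ lying over the same cell as $z$. This yields
$$\|f_k\|_{L^2(G_k)}\le C\|f_k\|_{L^2(G_{k-1})}+C\sqrt{\cD}.$$
Recall that $L$ does not depend on $\eps$. By induction and \eqref{shift}, the norms of $f_k$, and hence of $f_n$, in $L^2(G_k)$ are at most $C\eps^{-\alpha}\sqrt{\cD}$ for $n\le k\le n+L$. These sets $G_k$ cover the complement of $\cY_n$.
\end{proof}

\subsection{The flux estimate}
\begin{proposition}\label{prop:flux}
Let $g(x,I)$ be bounded in $C^1$, with $\langle g\rangle=0$. Then
\begin{equation}\label{flux}
\Big|\int R_{n-M}\,g(z_n)\,d\mu\Big|\le C\eps^\alpha\sqrt{\cD_n}+C\mu(\cY_n).
\end{equation}
\end{proposition}
\begin{proof}
Since $\langle g\rangle=0$, we may replace $R_{n-M}$ by $f=R_{n-M}-\bar\rho(I_n)$. This function is bounded and compactly supported. By Proposition \ref{prop:mm}, its norm outside $\cY_n$ is at most $C\eps^{-\alpha}\sqrt{\cD}$.

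Integrating in one angle at a time, we write $g=\sum_{l=1}^d\partial_{x^l}g_l$, where the $g_l$ are periodic and bounded in $C^1$. Apply Lemma \ref{lem:fields} with $k=n$ and $\kappa'=K^{-1/10}$. Let $X_l$ be the field $X_u^-$ for the $l$-th basis vector $u$, and put
$$\chi=\prod_{n-M<i<n}\chi_0\big(\Delta_i/(2\kappa')\big).$$
This function is supported in $\Sigma^-$. An integration by parts gives
$$\int fg\,d\mu=\int fw\,d\mu-\sum_l\int\chi g_l\,X_lf\,d\mu,\qquad w=g-\sum_l\big(\chi X_lg_l+g_l\operatorname{div}_\mu(\chi X_l)\big).$$

By \eqref{dI}, $\sum_lX_lg_l=g+O(1/\lambda)$. By Lemma \ref{lem:fields} and \eqref{der}, $\operatorname{div}_\mu(\chi X_l)=O(K^{-4/5}+\delta)$. By \eqref{onesite}, $\|1-\chi\|\le CK^{-s/20}$. So $w$ is bounded and $\|w\|\le C\eps^{2\alpha}$. It follows that
$$\Big|\int fw\,d\mu\Big|\le C\eps^\alpha\sqrt{\cD}+C\mu(\cY_n).$$
For the remaining terms, \eqref{along} and Proposition \ref{prop:mm} give
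$$\|\chi X_lf\|\le CK^{-1}\sqrt{\cD}+C\lambda^{-1}\|\nabla\bar\rho\|\le\frac{C\sqrt{\cD}}{K\kappa^2}\le C\eps^\alpha\sqrt{\cD}.$$
\end{proof}

\subsection{The diffusion limit}
\begin{proof}[Proof of Theorem \ref{thm:main} (ii)]
Let $(z_n)$ be the $\eta$-orbit of a point with density $\rho_0$, where the $\eta_j$ are independent and uniform in $[-\sigma,\sigma]^d$. It is a Markov chain, and we denote its filtration by $(\mathcal F_n)$.

{\bf Step 1: dissipation.} Let $\tau\le\tau_*$ be a stopping time. Let $\rho_k$ and $\tilde\rho_k\le\rho_k$ be the densities of $z_k$ on the events $\{\tau\ge k\}$ and $\{\tau>k\}$. Then $\rho_{k+1}$ is the convolution in $I$ of $\tilde\rho_k\circ F_k^{-1}$ with the law of $\eta_{k+1}/\lambda$. In particular, $0\le\rho_k\le\|\rho_0\|_\infty$. Moreover,
$$\E_\eta\int R_{k+1}R_k\,d\mu\ge\E_\eta\int R_{k+1}\,\tilde\rho_k(z_k)\,d\mu=\|\rho_{k+1}\|^2,$$
so that $\E_\eta\|R_{k+1}-R_k\|^2\le\|\rho_k\|^2-\|\rho_{k+1}\|^2$.

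The multiplier $\mathfrak m(t)=\prod_l\frac{\sin t_l}{t_l}$ satisfies $|t|^2\mathfrak m^2\le C(1-\mathfrak m^2)$. Plancherel's formula then gives
$$\frac{\sigma^2}{\lambda^2}\|\partial_I\rho_{k+1}\|^2\le C\big(\|\rho_k\|^2-\|\rho_{k+1}\|^2\big).$$
Both bounds telescope, and therefore
\begin{equation}\label{diss}
\sum_{n>L+M}\E_\eta\cD_n\le C.
\end{equation}

{\bf Step 2: approximate martingales.} Let $\varphi(I)$ be smooth. By \eqref{map}, with $W=W_n^\eps$ evaluated at $z_n$,
$$I_{n+1}-I_n=-\delta\,\partial_xW+\delta^2(\partial_xW\cdot\partial_I)\partial_xW+O(\delta^3).$$
Two integrations by parts in $x$ show that
$$\langle(\partial_xW\cdot\partial_I)\partial_xW\rangle=\frac12\nabla\cdot\langle\partial_xW\,\partial_xW^T\rangle .$$
Hence
$$\varphi(I_{n+1})-\varphi(I_n)=\delta\,g^{(n)}(z_n)+\delta^2\cL_n\varphi(I_n)+o(\delta^2),\qquad\cL_n=\frac12\nabla\cdot(D_n\nabla),$$
where $g^{(n)}$ is bounded in $C^1$ and has mean exactly zero in $x$.

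In $\sum_{n\le N}\mathbf 1_{\tau>n}\,g^{(n)}(z_n)$, we may replace $\mathbf 1_{\tau>n}$ by $\mathbf 1_{\tau\ge n-M}$ and omit the terms $n\le L+M$. This affects a bounded number of terms. By the Markov property,
$$\E\big[\mathbf 1_{\tau\ge n-M}\,g^{(n)}(z_n)\big]=\E_\eta\int R_{n-M}\,g^{(n)}(z_n)\,d\mu.$$
We now use \eqref{flux}, \eqref{diss}, \eqref{small} and the Cauchy--Schwarz inequality:
$$\delta\,\Big|\E\sum_{n<\tau}g^{(n)}(z_n)\Big|\le C\delta\big(1+\eps^\alpha\sqrt N+N\eps^2\big)\le C(\delta+\eps^\alpha).$$
Consequently, the process
$$\mathcal M_n=\varphi(I_n)-\varphi(I_0)-\delta^2\sum_{k<n}\cL_k\varphi(I_k)$$
satisfies $\E\mathcal M_\tau\to0$, uniformly over the stopping times $\tau\le\tau_*$.

Given stopping times $\tau_1\le\tau_2\le\tau_*$, take $\tau$ equal to $\tau_2$ on an event of $\mathcal F_{\tau_1}$ and to $\tau_1$ elsewhere. We obtain, uniformly in $\tau_1$ and $\tau_2$,
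\begin{equation}\label{mart}
\E\,\big|\E[\mathcal M_{\tau_2}-\mathcal M_{\tau_1}\mid\mathcal F_{\tau_1}]\big|\to0.
\end{equation}

{\bf Step 3: passage to the limit.} We apply \eqref{mart} to the coordinate functions and to $|I|^2$. This gives
$$\E|I_{\tau_2}-I_{\tau_1}|^2\le C\delta^2\,\E(\tau_2-\tau_1)+o(1).$$
By Aldous's criterion \cite{Ald78}, the bounded processes $t\mapsto I_{\lfloor qt/\delta^2\rfloor\wedge\tau_*}$ are tight. Their limit points are continuous, since the jumps are $O(\delta)$.

By \eqref{mart} and \eqref{sumD}, every limit point solves the martingale problem for $\cL$ until it reaches $\partial\cU'$. The operator $\cL$ is elliptic with smooth coefficients, so this problem has a unique solution \cite{SV79}. By Proposition \ref{prop:shad}, the $0$-orbits have the same limit points. By Proposition \ref{prop:red}, they stay within $O(\delta)$ of the solution of \eqref{eq-I} up to the index $\tau_*$.

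Finally, $\overline\cU\subset\cU'$, and an elliptic diffusion crosses the smooth hypersurface $\partial\cU$ as soon as it reaches it. So stopping at the exit from $\cU$ is almost surely continuous at the limit paths. The continuous mapping theorem ends the proof. All the estimates were uniform in $c\notin\cX_\eps$.
\end{proof}

\subsection{Application to the Schr\"odinger chain}
\begin{proof}[Proof of Corollary \ref{coro}]
In this proof, subscripts denote sites. Put $u_l=\sqrt{I_l}\,e^{-i\theta_l}$. The mass $\sum_lI_l=1$ is conserved. In the variables $(\theta_l-\theta_0,I_l)_{1\le l\le d}$, equation \eqref{chain} takes the form \eqref{eq-I} on the open simplex, with $\omega_l=\varpi_l-\varpi_0$ and
$$V=\frac12\sum_{l=0}^dI_l^2+2\sum_{l=1}^d\sqrt{I_{l-1}I_l}\,\cos(\theta_l-\theta_{l-1}),\qquad I_0=1-\sum_{l=1}^dI_l.$$
The function $h$ is a positive definite quadratic polynomial, and the $d$ bonds give $d$ independent harmonics. So Assumption \ref{hyp1} holds. Formula \eqref{defL} becomes
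$$\cL=\sum_{l=1}^dw_l\,(\partial_{I_l}-\partial_{I_{l-1}})\,I_{l-1}I_l\,(\partial_{I_l}-\partial_{I_{l-1}}).$$
This is the generator of a Brownian energy process \cite{GKRV09}. Since $\cL(-\sum_l\log I_l)=2\sum_lw_l$ is constant, the process does not reach the boundary of the simplex in finite time.

As $V$ is a trigonometric polynomial, a single $Q_0$ serves for an increasing sequence of domains $\cU$ exhausting the simplex. For almost every $c$, Theorem \ref{thm:main} applies to all of them along $\eps=1/n$. So the convergence holds without stopping. The heat equation follows from
$$\cL I_l=w_{l+1}(I_{l+1}-I_l)-w_l(I_l-I_{l-1}).$$

For the last assertion, note that $\cL$ preserves each space of polynomials of bounded degree on the simplex. On such a space it is symmetric and non-positive with respect to the uniform measure, and its kernel consists of the constants. Hence every moment converges to its uniform average as $t\to\infty$.
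\end{proof}

\end{document}
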